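\documentclass[reqno,12pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bH}{\overline{\mathbb{H}}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\CcI}{\mathcal{C}^\infty_{\mathrm c}}
\DeclareMathOperator{\supp}{supp}

\title[The holographic limit of the $\phi^4$ field]{The holographic limit of the $\phi^4$ field on AdS$_2$ at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $\phi^4$ quantum field on two-dimensional anti-de Sitter space, in Euclidean signature and with an arbitrary coupling constant, and prove that it has a boundary value at conformal infinity. The boundary field is reflection positive and conformally covariant. It is not a generalized free field: its connected four-point function vanishes nowhere. As the bare mass varies, its scaling dimension takes every value above the Breitenlohner--Freedman threshold $1/2$.
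\end{abstract}

\maketitle

\section{Introduction \& main results}

Linear quantum fields on asymptotically anti-de Sitter spacetimes are by now on a firm footing. Building on the well-posedness theory of Vasy \cite{Va} and Warnick \cite{Wa}, Wrochna \cite{Wr} and Gannot--Wrochna \cite{GW} constructed two-point functions satisfying a holographic Hadamard condition, and showed that their weighted traces define a quantum field on the conformal boundary. See \cite{DW} for the associated algebras, and \cite{CS,CDJ} for recent work on timelike boundaries. In spacetime dimension $n$ and for Dirichlet conditions, the boundary field is
\begin{equation}\label{eq:dictionary}
\mathcal O=\lim_{x\to0}x^{-\Delta}\phi,\qquad \Delta=\tfrac{n-1}{2}+\nu .
\end{equation}
Here $x$ is a boundary defining function and $\nu>0$ is determined by the mass. This is a generalized free field, so its correlation functions are all given by Wick's rule.

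The point of holography, however, is to produce \emph{interacting} boundary theories \cite{Wi,BDHM}. It is generally assumed that \eqref{eq:dictionary} still makes sense for an interacting field on anti-de Sitter (AdS) space, with a renormalized exponent. This assumption underlies the bootstrap approach to massive field theory \cite{PPTRV}, and the $\phi^4$ model on AdS$_2$ has been studied numerically from this point of view \cite{HMPV}.

Much less has been proved. Rehren's correspondence \cite{Re} concerns local algebras, and does not provide boundary fields. Bertola, Bros, Moschella and Schaeffer \cite{BBMS} derive the properties of $\mathcal O$ from the hypothesis that the limit exists. Gottschalk and Thaler \cite{GT1} treat interactions with a volume cutoff, which breaks conformal invariance; for an exponential interaction they found that their generating functional becomes trivial when the cutoff is removed \cite{GT2}. The other examples known to us are built from free or conformal fields in the bulk, as in \cite{DF}.

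In this article we establish \eqref{eq:dictionary} for the $\phi^4$ field on AdS$_2$, for every value of the coupling constant, and we show that $\mathcal O$ is interacting. To our knowledge this is the first non-perturbative construction of the holographic limit for a bulk theory which is neither conformal nor built from free fields.

There are two obstacles. The exponent $\Delta$ is not known in advance, and it is not enough to identify it as a rate of decay: a logarithmic correction to the decay would make the limit \eqref{eq:dictionary} vanish. Moreover, one must show that the interaction is still visible at infinity. Outside the perturbative regime the standard correlation inequalities bound the size of the connected four-point function from above, whereas a lower bound is needed.

We work on Euclidean AdS$_2$, that is, on the hyperbolic plane
\[
\HH=\{z=(x,y):x>0\},\qquad g=\frac{dx^2+dy^2}{x^2},\qquad L=-x^2(\pa_x^2+\pa_y^2).
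\]
Given $\lambda>0$, $\sigma\in\RR$ and a disc $\Omega\Subset\HH$, let
\begin{equation}\label{eq:measure}
d\mu_\Omega=\frac{e^{-V_\Omega}\,d\mu^0_\Omega}{\int e^{-V_\Omega}\,d\mu^0_\Omega},\qquad V_\Omega=\int_\Omega V\,dz,\qquad V=\frac\lambda4\,\wick{\phi^4}+\frac\sigma2\,\wick{\phi^2}.
\end{equation}
Here $\mu^0_\Omega$ is the Gaussian free field with Dirichlet conditions on $\pa\Omega$, $dz$ is the hyperbolic area, and Wick ordering refers to $L^{-1}$.

\begin{theo}[The scaling dimension]\label{theo:bulk}
For each $\lambda>0$ there is $\sigma_*\in\RR$ with the following properties. If $\sigma>\sigma_*$, then as $\Omega$ increases to $\HH$ the measures $\mu_\Omega$ converge, weakly and with all moments, to a measure $\mu$ on $\mathcal D'(\HH)$. This measure is invariant under all isometries and reflection positive across every geodesic. Its two-point function is a function $G$ of the distance, and
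\[
\lim_{t\to\infty}e^{\Delta t}G(t)=Z
\]
for some $\Delta>1/2$ and $0<Z<\infty$. The map $\sigma\mapsto\Delta$ is continuous and non-decreasing from $(\sigma_*,\infty)$ onto $(1/2,\infty)$.
\end{theo}

For $\lambda=0$ one has $\sigma_*=-1/4$ and $\Delta=1/2+(\sigma+1/4)^{1/2}$, so $\sigma_*$ plays the role of the Breitenlohner--Freedman bound. Theorem \ref{theo:bulk} says that the whole range $\nu>0$ of the linear Dirichlet theory is realized at every coupling.

Let $S_n$ denote the Schwinger functions (moments) of $\mu$. Our main result is the following.

\begin{theo}[The boundary field]\label{theo:boundary}
Let $\lambda>0$ and $\sigma>\sigma_*$. For all $n$ and all distinct $y_1,\dots,y_n\in\RR$, the limit
\[
\cS_n(y_1,\dots,y_n)=\lim_{z_i\to(0,y_i)}(x_1\cdots x_n)^{-\Delta}S_n(z_1,\dots,z_n)
\]
exists. The functions $\cS_n$ are continuous and symmetric, vanish for odd $n$, and have the following properties.
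\begin{enumerate}\itemsep4pt
\item For $\gamma\in\mathrm{PGL}_2(\RR)$,
\[
\prod_i|\gamma'(y_i)|^\Delta\,\cS_n(\gamma y_1,\dots,\gamma y_n)=\cS_n(y_1,\dots,y_n).
\]
\item They are reflection positive and satisfy the cluster property.
\item $\cS_2(y_1,y_2)=Z|y_1-y_2|^{-2\Delta}$, and $0\le \cS_{2n}\le\sum_{\mathrm{pairings}}\prod\cS_2$.
\item The boundary field is not Gaussian. More precisely, for all distinct $y_1,\dots,y_4$,
\[
\cS_4(y_1,y_2,y_3,y_4)<\sum_{\mathrm{pairings}}\cS_2(y_i,y_j)\,\cS_2(y_k,y_l).
\]
\end{enumerate}
\end{theo}

Properties (1)--(3) contain the Osterwalder--Schrader axioms in one dimension, the growth condition being supplied by (3). By \cite{OS}, the $\cS_n$ therefore continue to Wightman distributions of positive energy on the boundary of the Lorentzian Poincar\'e patch. The two-point function is a multiple of $(t-t'-i0)^{-2\Delta}$. It has the one-sided wavefront set found for linear fields in \cite{Wr,GW}, and the interaction first appears in the four-point function.

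The bound $Z>0$ is the AdS counterpart of the existence of a one-particle state, and (4) is the counterpart of non-trivial scattering. In flat space the former is known at small coupling \cite{GJS} and for almost every mass in the single-phase region \cite{GJ74}, and the latter at small coupling \cite{OSe,EEF}. It is the negative curvature that allows us to remove these restrictions. We stress that our results are confined to two bulk dimensions, to the exact AdS metric, and to $\Delta>1/2$. We do not show that $\mathcal O$ generates the bulk Hilbert space.

To prove $Z>0$ we apply the Lieb--Simon inequality across a geodesic and obtain $G(2t)\le KG(t)^2$, an analogue of Ancona's inequality for Green functions \cite{An}. To prove (4) we use the transformation of Ellis and Monroe \cite{EM}, which exhibits minus the connected four-point function as the total mass of a positive measure. If this mass vanishes at one boundary configuration, then so does the integral of every local observable. Two particular observables yield a transport equation, which carries the vanishing from infinity into the bulk. There it contradicts the field equation.

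The article is organized in the following way. Section \ref{sec:finite} collects standard facts about the model in finite volume, and Section \ref{sec:apriori} contains two estimates that are uniform in the volume. In Section \ref{sec:infinite} we construct $\mu$ and determine the range of $\Delta$. The proof of Theorem \ref{theo:bulk} is completed in Section \ref{sec:atom}. Section \ref{sec:boundary} treats the boundary limit, and Section \ref{sec:nontrivial} its non-triviality. Two elementary estimates are deferred to Appendix \ref{app}.

\section{Fields in finite volume}\label{sec:finite}

\subsection{Basic definitions}

We identify $z=(x,y)$ with $y+ix$, so that the hyperbolic distance satisfies
\begin{equation}\label{eq:distance}
\cosh d(z,w)=1+\frac{|z-w|^2}{2x(z)x(w)}.
\end{equation}
A function $F$ on $(0,\infty)$ is identified with the kernel $F(z,w)=F(d(z,w))$, and $*$ denotes composition of kernels with respect to $dz$. Set
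\[
\ell(t)=1+\max(0,-\log t),\qquad \kappa_s(t)=e^{-st}\ell(t).
\]
The free propagators $C_m=(L+m^2)^{-1}$ decrease pointwise to zero as $m\to\infty$. They satisfy $C_m\le K\kappa_s$ if $s\ge1$ and $s(s-1)\le m^2$. We write
\[
C(z,w)=C_0(z,w)=\frac1{2\pi}\log\frac{|z-\bar w|}{|z-w|}.
\]

By a \emph{region} we mean a disc $\Omega\Subset\HH$, or the intersection of such a disc with $\{y<0\}$. Regions are convex in the Euclidean sense. Let $\ell_\Omega(z)=\ell(d(z,\pa\Omega))$. For each $p<\infty$,
\begin{equation}\label{eq:logint}
\int_{\Omega\cap\{d(z,v)<1\}}\ell_\Omega(v)^p\,dv\le K
\end{equation}
uniformly in $z$ and in the region. Constants $K$ never depend on $\Omega$. They may depend on $\lambda$ and $\sigma$ unless we say otherwise.

Let $C_{m,\Omega}$ be the Dirichlet Green function of $L+m^2$ in $\Omega$, and $C_\Omega=C_{0,\Omega}$. By the maximum principle,
\begin{equation}\label{eq:bm}
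0\le (C_m-C_{m,\Omega})(z,z)\le K\ell_\Omega(z),
\end{equation}
uniformly in $m$. Set $b_\Omega(z)=(C-C_\Omega)(z,z)$.

The measure $\mu^0_\Omega$ is the centered Gaussian with covariance $C_\Omega$. If $\phi_\eps$ is a mollification of the field and $H_k(\,\cdot\,;c)$ is the monic Hermite polynomial of variance $c$, then
\[
\wick{\phi^k}=\lim_{\eps\to0}H_k\big(\phi_\eps;\ \textstyle\int\phi_\eps^2\,d\mu^0_\Omega+b_\Omega\big).
\]
We write $V'=\sigma\phi+\lambda\,\wick{\phi^3}$, and similarly $V^{(k)}$ for the higher derivatives. We define $\mu_\Omega$ by \eqref{eq:measure} for every region, and also allow $\lambda=0$, $\sigma>0$. For discs the construction commutes with isometries.

Expectations are denoted by $\langle\,\cdot\,\rangle_\Omega$, moments by $S_{n,\Omega}$ and cumulants by $U_{n,\Omega}$. They vanish for odd $n$. We put $G_\Omega=S_{2,\Omega}$.

On $\overline\Omega$, Wick ordering with respect to $C$ differs from the usual Euclidean one by a smooth change of variance. Thus $\mu_\Omega$ is the half-Dirichlet $P(\phi)_2$ measure of \cite{GRS}, for an even quartic polynomial with smooth coefficients and a positive leading coefficient. We use three standard facts about it; see \cite{GRS}, \cite[Chapters V, VIII]{Si} and \cite[Chapters 8--10]{GJ}.

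\smallskip
\noindent\emph{Stability.} Smeared Wick powers and $e^{-V_\Omega}$ belong to $L^p(\mu^0_\Omega)$ for all $p<\infty$.

\smallskip
\noindent\emph{Reflection positivity.} Suppose that $\Omega$ is invariant under the reflection $\theta$ in a geodesic. Then $\langle\theta F\cdot F\rangle_\Omega\ge0$ for real square integrable functions $F$ of the field on one side of the geodesic. The same holds for products of independent copies of $\mu_\Omega$.

\smallskip
\noindent\emph{Lattice approximation.} For $a>0$, consider real variables $\phi_i$ indexed by $i\in\Omega\cap a\mathbb Z^2$, set to zero at the other sites, with the weight
\begin{equation}\label{eq:lattice}
\exp\Big(-\frac12\sum_{i\sim j}(\phi_i-\phi_j)^2-\sum_i a^2x_i^{-2}V_i(\phi_i)\Big).
\end{equation}
The first sum is over nearest-neighbor bonds. The polynomial $V_i$ is $V$, Wick ordered with the Dirichlet Green function of the lattice half-plane, so it does not depend on $\Omega$. As $a\to0$, joint moments of smeared Wick powers converge to those of $\mu_\Omega$. The same holds for smeared products of Wick powers of independent copies.

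\subsection{The Schwinger--Dyson equation}

Let $D\subset\Omega$ be a region. Under $\mu^0_\Omega$ we can write $\phi=\xi+\phi'$, where $\xi$ has law $\mu^0_D$, and $\phi'$ is independent of $\xi$ and restricts to a harmonic function $h$ on $D$. If $D=\Omega$, then $h=0$. Translating $\xi$ by $C_Df$, for $f\in\CcI(D)$, gives the following identity of formal power series:
\[
\log\langle e^{\phi(f)}\rangle_\Omega=\tfrac12C_D(f,f)+\log\Big\langle\exp\Big(h(f)-\sum_{k=1}^4\frac1{k!}\int_D V^{(k)}\,(C_Df)^k\Big)\Big\rangle_\Omega .
\]
Hence $U_{n,\Omega}(z_1,\dots,z_n)$, minus $C_D(z_1,z_2)$ if $n=2$, is a universal polynomial in the joint moments of
\begin{equation}\label{eq:blocks}
h(z_i),\qquad \int_DV^{(|I|)}(v)\prod_{i\in I}C_D(z_i,v)\,dv,\qquad I\subset\{1,\dots,n\},\ 1\le|I|\le4 .
\end{equation}
The products of Green functions in \eqref{eq:blocks} are bounded and continuous functions of the $z_i$, with values in $L^2(D)$.

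Taking $D=\Omega$, we see that $G_\Omega-C_\Omega$ and $U_{n,\Omega}$, $n\ge4$, are bounded and continuous, also at coincident points. They depend continuously on $(\lambda,\sigma)$ in the supremum norm. Set
\[
\tau_\Omega(z)=(G_\Omega-C)(z,z).
\]
Correlation functions of Wick powers at distinct points are then continuous functions. They are given by the moment--cumulant formula, in which a pairing of two legs at the same point $z$ contributes $\tau_\Omega(z)$.

If $F$ is a product of Wick powers at points different from $z$, Gaussian integration by parts gives
\begin{equation}\label{eq:SDgeneral}
L_z\langle\phi(z)F\rangle_\Omega=-\langle V'(z)F\rangle_\Omega .
\end{equation}
For the two-point function it gives
\begin{equation}\label{eq:SD}
G_\Omega=C_\Omega-C_\Omega*\langle V'\phi\rangle_\Omega,\qquad \langle V'(z)\phi(w)\rangle_\Omega=M_\Omega(z)G_\Omega(z,w)-R_\Omega(z,w),
\end{equation}
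where
\[
M_\Omega=\sigma+3\lambda\tau_\Omega,\qquad R_\Omega(z,w)=-\lambda U_{4,\Omega}(z,z,z,w).
\]
The first identity in \eqref{eq:SD} also holds on the lattice. For a test function $f$, the lattice version of $\langle V'(\cdot)\phi(f)\rangle_\Omega$ is bounded in $L^2$ and converges weakly. It follows that the lattice two-point function $G^a_\Omega(\cdot,f)$ converges to $G_\Omega(\cdot,f)$ boundedly and locally uniformly.

\subsection{Correlation inequalities}

The weight \eqref{eq:lattice} is an even $\phi^4$ ferromagnet, and enlarging $\Omega$ only adds ferromagnetic bonds. The following known lattice inequalities therefore pass to $\mu_\Omega$.

\begin{prop}\label{prop:ineq}
For every region, the following hold at distinct points.
\begin{enumerate}\itemsep4pt
\item $S_{n,\Omega}$ is non-negative, non-decreasing in $\Omega$, and non-increasing in $\sigma$.
\item $S_{2n,\Omega}\le\sum_{\mathrm{pairings}}\prod G_\Omega$. If $n$ points are split into two groups $I,J$, then
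\[
0\le S_{n,\Omega}(z_I,z_J)-S_{|I|,\Omega}(z_I)S_{|J|,\Omega}(z_J)\le K_n\sum\nolimits'\prod G_\Omega,
\]
where the sum is over the pairings in which some pair joins $I$ to $J$.
\item $-6\lambda\int_\Omega\prod_{i=1}^4G_\Omega(z_i,v)\,dv\le U_{4,\Omega}(z_1,\dots,z_4)\le0$.
\end{enumerate}
\end{prop}

Part (1) is due to Griffiths. For (2) see \cite{Ne,BFSp} and \cite[Section 4.3]{GJ}. Part (3) combines the Lebowitz inequality with the first skeleton inequality of \cite{BFSo1}, which holds at every coupling. By continuity, (3) remains true at coincident points, so
\begin{equation}\label{eq:R}
0\le R_\Omega\le6\lambda^2\,G_\Omega^3*G_\Omega,
\end{equation}
where $G_\Omega^3$ is the pointwise cube. Similarly,
\begin{equation}\label{eq:riccati}
-\pa_\sigma G_\Omega=G_\Omega*G_\Omega+\tfrac12\int U_{4,\Omega}(\cdot,\cdot,v,v)\,dv\le G_\Omega*G_\Omega .
\end{equation}

We also need the Lieb--Simon inequality, which we use only on the lattice (see \cite{Li}, and \cite{BFSp} for $\phi^4$ spins). If $D\subset\Omega$, and $i\in D$, $k\in\Omega\setminus D$ are lattice sites, then
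\begin{equation}\label{eq:LS}
G^a_\Omega(i,k)\le\sum_{j'\in D,\ j\in\Omega\setminus D,\ j'\sim j}G^a_D(i,j')\,G^a_\Omega(j,k).
\end{equation}

\section{A priori estimates}\label{sec:apriori}

From now on $\lambda>0$ is fixed.

\begin{defi}
We say that $\sigma$ is \emph{subcritical} if there are $s>1/2$ and $K$ such that $G_\Omega\le K\kappa_s$ for all regions $\Omega$.
\end{defi}

\subsection{Large mass}

The first estimate adapts the continuity argument of Brydges, Fr\"ohlich and Sokal \cite{BFSo2}.

\begin{lemm}\label{lem:largemass}
Given $s>1$, for all sufficiently large $\sigma$ there is $K$ such that $G_\Omega\le K\kappa_s$ for all regions. Furthermore, for every $\sigma\in\RR$ there is $K$ such that
\begin{equation}\label{eq:taulower}
\tau_\Omega\ge-K\ell_\Omega\quad\text{for all regions }\Omega .
\end{equation}
\end{lemm}

\begin{proof}
Choose $m_0$ with $C_{m_0}\le K\kappa_{s+2}$, and let $m\ge m_0$. Let $c_m\geq 0$ be the constant $(C-C_m)(z,z)$. For $t\in[0,1]$, consider the model with parameters $(t\lambda,\ m^2+3t\lambda c_m)$, and set
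\[
E=G_\Omega-C_{m,\Omega},\qquad \|E\|=\sup_{z,w}e^{sd(z,w)}|E(z,w)|.
\]
For fixed $\Omega$ and $m$, the norm $\|E\|$ is continuous in $t$ and vanishes at $t=0$. The parameters were chosen so that
\begin{equation}\label{eq:Mdiff}
M_\Omega(v)-m^2=3t\lambda\big(E(v,v)-(C_m-C_{m,\Omega})(v,v)\big).
\end{equation}
By \eqref{eq:SD} and the resolvent identity,
\[
E=C_{m,\Omega}*\big(R_\Omega-(M_\Omega-m^2)G_\Omega\big).
\]
We have $G_\Omega\le K(1+\|E\|)\kappa_s$. Hence \eqref{eq:bm}, \eqref{eq:R}, \eqref{eq:Mdiff} and Lemma \ref{lem:conv} give
\[
\big|R_\Omega-(M_\Omega-m^2)G_\Omega\big|(v,w)\le K(1+\|E\|)^4\ell_\Omega(v)\kappa_s(v,w),
\]
with $K$ independent of $m$ and $t$. By the triangle inequality and Cauchy--Schwarz,
\[
\|E\|\le K(1+\|E\|)^4\,\big\|e^{(s+1)d}C_m\big\|_{L^2(\HH)}\,\sup_{z,w}\Big(\int_\Omega e^{-2d(z,v)}\ell_\Omega(v)^2\ell(v,w)^2dv\Big)^{1/2}.
\]
The last factor is bounded by \eqref{eq:logint}. The $L^2$ norm tends to zero as $m\to\infty$, by dominated convergence. For large $m$ the value $\|E\|=1$ is therefore excluded, and so $\|E\|<1$ at $t=1$, for every region.

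This proves both assertions for $\sigma=m^2+3\lambda c_m$ with any sufficiently large $m$, the second one by \eqref{eq:bm} and \eqref{eq:Mdiff}. Since $G_\Omega$ and $\tau_\Omega$ are non-increasing in $\sigma$, the lemma follows.
\end{proof}

\subsection{Local estimates}

Next we show that a bound on the two-point function controls all Wick powers.

\begin{lemm}\label{lem:local}
Let $\sigma$ be subcritical, $B$ a disc, and $p<\infty$. There is $K$ such that the following hold for all sufficiently large discs $\Omega$.
\begin{enumerate}\itemsep4pt
\item If $h$ is the harmonic part of $\phi$ in $B$, then $\langle\|h\|_{L^6(B)}^p\rangle_\Omega\le K$.
\item Let $\phi_1,\dots,\phi_4$ be independent fields with law $\mu_\Omega$, and let $0\le k_r\le4$. For $f\in L^2(B)$, the variable $Y=\int f\prod_r\wick{\phi_r^{k_r}}$ satisfies $\langle|Y|^p\rangle\le K\|f\|_{L^2}^p$.
\end{enumerate}
\end{lemm}

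\begin{proof}
(1) We have $h(z)=\phi(\varpi_z)$, where $\varpi_z$ is harmonic measure on $\pa B$. Since $G_\Omega\le KC$ near $\overline B\times\overline B$, Proposition \ref{prop:ineq}(2) gives
\[
\langle h(z)^{2n}\rangle_\Omega\le K_nC(\varpi_z,\varpi_z)^n=K_nb_B(z)^n .
\]
This is integrable over $B$.

(2) Choose a disc $D\Supset B$ and $\chi\in\CcI(D)$ equal to one near $\overline B$. Let $h$ now be the harmonic part of $\phi$ in $D$. Conditionally on $\phi'$, the field $\xi$ has density $Z_h^{-1}e^{-V_D(\xi+h)}$ with respect to $\mu^0_D$, where $Z_h$ is the normalization. On $B$ the field $\phi$ agrees with $\zeta=\xi+\chi h$. By the Cameron--Martin formula, $\zeta$ has the conditional density
\[
\rho(\zeta)=Z_h^{-1}e^{-V_D(\zeta+(1-\chi)h)}\exp\big(\zeta(L(\chi h))-\tfrac12\|\nabla(\chi h)\|_{L^2}^2\big).
\]
Since $h$ is harmonic, $\|\nabla(\chi h)\|_{L^2}\le K\|h\|_{L^6(D)}$. We bound $Z_h^{-1}$ by Jensen's inequality, and then apply Cauchy--Schwarz and Lemma \ref{lem:nelson}. This gives
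\[
\log\|\rho\|_{L^2(\mu^0_D)}\le K(1+\|h\|_{L^6(D)})^4 .
\]
For four copies the conditional density is a product, which we again denote by $\rho$. It satisfies $\|\rho\|_{2}\le e^N$, where $N=K\sum_r(1+\|h_r\|_{L^6(D)})^4\ge1$.

In the rest of the proof, norms refer to $(\mu_D^0)^{\otimes4}$. Let $q=2N$. Interpolation with $\|\rho\|_1=1$ gives $\|\rho\|_{q'}\le e$. Since $Y$ is a polynomial of degree at most $16$ in the Gaussian fields, hypercontractivity shows that for $p\ge2$,
\[
\int|Y|^p\rho\le e\,\|Y\|_{pq}^p\le e\,(pq)^{8p}\|Y\|_2^p\le KN^{8p}\|f\|_{L^2}^p .
\]
It remains to average over the $h_r$, using (1) for the disc $D$.
\end{proof}

\section{The infinite volume limit}\label{sec:infinite}

\subsection{Construction}

Let $\sigma$ be subcritical. By Proposition \ref{prop:ineq}, $S_{n,\Omega}$ increases to a finite limit $S_n$ as the disc $\Omega$ increases to $\HH$. The limit does not depend on the exhaustion, and it obeys the Gaussian bound. Hence the characteristic functionals converge, and $\mu_\Omega$ converges weakly to a measure $\mu$ with moments $S_n$.

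Isometries permute discs, so $\mu$ is invariant. Exhausting by discs symmetric about a given geodesic shows that $\mu$ is reflection positive.

Fix a large disc $D$. By Lemma \ref{lem:local}, the variables \eqref{eq:blocks} are locally bounded and equicontinuous functions of the $z_i\in D$ with values in $L^p(\mu_\Omega)$, uniformly in $\Omega$. Thus $G_\Omega-C$ and $U_{n,\Omega}$, $n\ge4$, converge locally uniformly to continuous functions $G-C$ and $U_n$. The same is then true of all correlation functions of Wick powers at distinct points. Consequently \eqref{eq:SDgeneral} and the inequalities of Proposition \ref{prop:ineq} hold for $\mu$.

By invariance, $G$ is a function of the distance and $\tau=\lim\tau_\Omega$ is a constant. Set
\[
M=\sigma+3\lambda\tau,\qquad R(z,w)=-\lambda U_4(z,z,z,w).
\]
Then
\begin{equation}\label{eq:SDinf}
(L+M)G=\delta+R,\qquad 0\le R\le6\lambda^2G^3*G .
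\end{equation}
In particular $L(G-C)\in L^p_{\mathrm{loc}}$ for all $p<\infty$, so $G-C$ is of class $\mathcal C^1$.

\subsection{The spectral representation}

Apply reflection positivity to points on a geodesic orthogonal to the mirror. It shows that $G(t+t')$ is a positive semi-definite kernel on $(0,\infty)$. Since $G$ is continuous and bounded at infinity, the Bernstein--Widder theorem gives a positive measure $\varrho$ on $[0,\infty)$ such that
\begin{equation}\label{eq:spectral}
G(t)=\int e^{-Et}\,d\varrho(E).
\end{equation}
This measure is non-zero because $G$ is singular at $t=0$. Define
\[
\Delta=\Delta(\sigma)=\min\supp\varrho,\qquad Z=\varrho(\{\Delta\}).
\]
Thus $G$ is smooth, positive, decreasing and log-convex. As $t\to\infty$,
\begin{equation}\label{eq:monotone}
e^{\Delta t}G(t)\searrow Z,\qquad -G'(t)/G(t)\searrow\Delta .
\end{equation}
In particular $\Delta>1/2$ is the exponential rate of decay of $G$, and it is non-decreasing in $\sigma$. At this stage $Z$ could be zero.

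The following bound is a consequence of the canonical commutation relations.

\begin{lemm}\label{lem:universal}
If $\sigma$ is subcritical and $\Delta(\sigma)\ge s\ge1/2$, then $G\le K\kappa_s$, where $K$ depends only on $s$.
\end{lemm}

\begin{proof}
Let $0<\eps\le1/2$ and $I=[1,1+\eps]$. For $y>0$, set
\[
F(y)=\int_{I\times I}G\big((x,y),(x',0)\big)\,dx\,dx' .
\]
Reflection positivity in $\{y=0\}$ and translation invariance give $F(y+y')^2\le F(2y)F(2y')$, so $F$ is convex.

The function $G+(2\pi)^{-1}\log|z-w|$ is of class $\mathcal C^1$ and even in $y$. Therefore only the logarithm contributes to $F'(0+)$. Since
\[
\frac1{2\pi}\,\frac{y}{(x-x')^2+y^2}\longrightarrow\frac12\,\delta(x-x')\quad\text{as }y\searrow0,
\]
we obtain $-F'(0+)=\eps/2$.

At $y=\eps$, formula \eqref{eq:distance} shows that the distance in the integrand is at most $2\eps$, and that its $y$-derivative is at least an absolute constant $c>0$. By convexity of $G$ and of $F$,
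\[
c\,\eps^2|G'(2\eps)|\le-F'(\eps)\le\eps/2 .
\]
Thus $|G'(t)|\le (ct)^{-1}$ for $t\le1$. For $t\ge1$, \eqref{eq:spectral} gives $|G'(t)|\le e^{-s(t-1)}|G'(1)|$. Now integrate from infinity.
\end{proof}

\subsection{The range of the scaling dimension}

The next argument follows the flat space proof of continuity of the mass \cite{GJ74}. The threshold $1/2$ is that of $L^2$ boundedness of $G$; compare \cite{Hu} for its role in non-amenable percolation.

\begin{prop}\label{prop:range}
The subcritical values of $\sigma$ form an interval $(\sigma_*,\infty)$ with $\sigma_*\in\RR$. The map $\sigma\mapsto\Delta(\sigma)$ takes this interval continuously onto $(1/2,\infty)$.
\end{prop}

\begin{proof}
For $s\ge1/2$, let $I_s$ be the set of subcritical $\sigma$ with $\Delta(\sigma)>s$. By Lemma \ref{lem:largemass} and monotonicity, $I_s$ is a non-empty interval which is unbounded above.

We first show that $I_s$ is open. Let $\sigma\in I_s$ and $s<s'<\Delta(\sigma)$. Write $G_\eps$ for the two-point function of a region $\Omega$ at the parameter $\sigma-\eps$. By Lemma \ref{lem:conv}, the series
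\[
H_\eps=\sum_{n\ge0}\eps^n\,G_0^{*(n+1)}
\]
converges for small $\eps\ge0$ and satisfies $H_\eps\le K\kappa_{s'}$, both uniformly in $\Omega$. It solves $\pa_\eps H_\eps=H_\eps*H_\eps$. By \eqref{eq:riccati},
\[
(G_\eps-H_\eps)_+\le\int_0^\eps\big((G_e-H_e)_+*G_e+H_e*(G_e-H_e)_+\big)\,de .
\]
Gr\"onwall's inequality in $L^2(\Omega\times\Omega)$ gives $G_\eps\le H_\eps$. Hence $\sigma-\eps\in I_s$.

Next we show that $I_{1/2}$ is bounded below. Let $\sigma$ be subcritical. By \eqref{eq:SDinf}, $G(\cdot,w)$ is a positive supersolution of $L+M$. Pair this inequality with the first Dirichlet eigenfunction of a large disc not containing $w$. Since the first eigenvalue tends to $1/4$ as the radius grows, we obtain $M\ge-1/4$. Therefore
\[
L(G-C)\le\tfrac14G+6\lambda^2G^3*G .
\]
As $G-C$ tends to zero at infinity, the maximum principle and the inequalities of H\"older and Young give
\[
\tau\le\|C\|_{L^{3/2}}\big(\tfrac14\|G\|_{L^3}+6\lambda^2\|G\|_{L^3}^4\big).
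\]
By Lemma \ref{lem:universal} with $s=1/2$, the right-hand side is bounded independently of $\sigma$. Hence $\sigma=M-3\lambda\tau$ is bounded below, and $I_{1/2}=(\sigma_*,\infty)$.

Finally, let $s>1/2$ and $\sigma_s=\inf I_s$. By Lemma \ref{lem:universal} and continuity in finite volume, $G_\Omega\le K\kappa_s$ holds at $\sigma_s$ for all regions. Thus $\sigma_s$ is subcritical and $\Delta(\sigma_s)\ge s$. Since $I_s$ is open, $\sigma_s\notin I_s$, and so $\Delta(\sigma_s)=s$. A monotone surjection between intervals is continuous.
\end{proof}

\section{Asymptotics of the two-point function}\label{sec:atom}

In the rest of the article $\sigma>\sigma_*$ is fixed. To finish the proof of Theorem \ref{theo:bulk} we must show that $Z>0$. We begin with a Harnack inequality.

\begin{lemm}\label{lem:harnack}
For each $s>\Delta$ there is $K$ such that
\begin{equation}\label{eq:harnack}
G(v,w)\le K\ell(v,w)\,e^{sd(z,v)}\,G(z,w)
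\end{equation}
for all distinct $z,v,w$. Furthermore, $G^3*G\le KG$.
\end{lemm}

\begin{proof}
By \eqref{eq:monotone}, $G(t')\le Ke^{s(t-t')}G(t)$ for $1\le t'\le t$. Since $G$ is decreasing and $G\le K\ell$, this implies \eqref{eq:harnack}.

As $\Delta>1/2$, we may take $s<3\Delta-1$. Then $\int G(z,v)^3e^{sd(z,v)}\ell(v,w)\,dv$ is bounded, which gives the second assertion.
\end{proof}

\begin{prop}\label{prop:submult}
There is $K$ such that $G(2t)\le KG(t)^2$ for all sufficiently large $t$.
\end{prop}

\begin{proof}
Let $\Gamma=\{y=0\}$ and $o=(1,0)$. Let $z_\pm\in\{\pm y>0\}$ be the points at distance $t$ from $o$ on the geodesic orthogonal to $\Gamma$. Fix a smooth function $0\le\eta\le1$ of $y/x$, equal to one on $\Gamma$ and supported in the strip $\Sigma=\{|y|\le x\}$. Dilations are isometries, so $L\eta$ is bounded.

Let $\Omega$ be a disc containing $z_\pm$, and put $D=\Omega\cap\{y<0\}$. Let $f_\pm\ge0$ be test functions supported near $z_\pm$, away from $\Sigma$. On the lattice, set $u=G^a_D(\cdot,f_-)$, extended by zero outside $D$. By \eqref{eq:LS},
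\[
G^a_\Omega(f_-,f_+)\le\sup_{j\in\Gamma\cap\Omega}G^a_\Omega(j,f_+)\cdot\sum_{j\in\Gamma}u_{j'},
\]
where $j'$ is the neighbor of $j$ in $\{y<0\}$.

Let $(L^au)_i=\sum_{j\sim i}(u_i-u_j)$. Outside $D$ we have $L^au\le0$, and on $\Gamma$ we have $(L^au)_j=-u_{j'}$. Summation by parts therefore gives
\[
\sum_{j\in\Gamma}u_{j'}\le-\sum_{i\notin D}\eta_i(L^au)_i=\sum_{i\in D}\big(\eta_i(L^au)_i-u_i(L^a\eta)_i\big).
\]
For $i\in D\cap\Sigma$, the lattice Schwinger--Dyson equation reads
\[
(L^au)_i=-a^2x_i^{-2}\langle V_i'(\phi_i)\phi(f_-)\rangle_D .
\]
Hence the last sum converges as $a\to0$. To bound the supremum in the limit, compare $\Omega$ with a larger disc and use local uniform convergence there. Using also \eqref{eq:SD}, we obtain
\begin{equation}\label{eq:flux}
G_\Omega(f_-,f_+)\le\sup_{\Gamma}G(\cdot,f_+)\int_D\big(\eta R_D-\eta M_DG_D-(L\eta)G_D\big)(v,f_-)\,dv .
\end{equation}

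Now $G_D\le G$. Moreover $R_D\le KG$ by \eqref{eq:R} and Lemma \ref{lem:harnack}, and $-M_D\le K\ell_D$ by \eqref{eq:taulower}. The integrand in \eqref{eq:flux} is thus at most $K\ell_D(v)G(v,f_-)$, and it vanishes outside $\Sigma$. Let $f_\pm$ tend to point masses. Since $d(z_+,\Gamma)=t$,
\[
G_\Omega(z_-,z_+)\le KG(t)\int_{D\cap\Sigma}\ell_D(v)\,G(v,z_-)\,dv .
\]

Here the negative curvature enters. For $v\in\Gamma$ we have $\cosh d(v,z_-)=\cosh t\,\cosh d(v,o)$, and $\Sigma$ lies within a bounded distance of $\Gamma$. Hence
\[
d(v,z_-)\ge t+d(v,o)-K\quad\text{for }v\in\Sigma .
\]
By \eqref{eq:monotone}, it follows that $G(v,z_-)\le KG(t)e^{-\Delta d(v,o)}$ on $\Sigma$ when $t$ is large. Cover $\Sigma$ by balls of a fixed radius with centers equally spaced along $\Gamma$, and use \eqref{eq:logint}. This gives $G_\Omega(z_-,z_+)\le KG(t)^2$, and it remains to let $\Omega$ increase to $\HH$.
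\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:bulk}]
With $K$ as in Proposition \ref{prop:submult}, set $f(t)=Ke^{\Delta t}G(t)$, so that $f(2t)\le f(t)^2$ for large $t$. Suppose that $f(t_0)<1$ for some large $t_0$. Then $f(2^nt_0)\le f(t_0)^{2^n}$, and $G$ decays at an exponential rate greater than $\Delta$. This is impossible, so $Z\ge1/K$. The other assertions were proved in Section \ref{sec:infinite}.
\end{proof}

\section{The boundary field}\label{sec:boundary}

Let $\bH=\{x\ge0\}$. We use a hat to denote multiplication by $x^{-\Delta}$ in each variable; thus $\hat\phi=x^{-\Delta}\phi$ and $\hat S_n=(x_1\cdots x_n)^{-\Delta}S_n$.

By Theorem \ref{theo:bulk} and \eqref{eq:distance}, $\hat G$ extends to a continuous positive function of two distinct points of $\bH$, and
\begin{equation}\label{eq:Ghat}
\hat G(z,w)=Z|z-w|^{-2\Delta}\quad\text{if }w\in\pa\bH .
\end{equation}
If $\theta z=r^2/\bar z$ is the reflection in the geodesic $\{|z|=r\}$, then
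\[
\cosh d(\theta z,w)=1+\frac{|r^2-\bar zw|^2}{2r^2x(z)x(w)} .
\]
Hence the function
\begin{equation}\label{eq:Gtheta}
(x(z)x(w))^{-\Delta}\,G(\theta z,w)
\end{equation}
extends continuously to pairs of points of $\bH$ lying strictly on the same side of this geodesic.

For functions $F$ of the field on one side, write $\|F\|_\theta^2=\langle\theta F\cdot F\rangle$. The Gaussian bound then shows that
\begin{equation}\label{eq:thetabound}
\|\hat\phi(z_1)\cdots\hat\phi(z_n)\|_\theta\ \text{ is bounded}
\end{equation}
as the $z_i$ approach distinct points of $\bH$ lying strictly on one side.

\begin{prop}\label{prop:extension}
The function $\hat S_n$ extends continuously to the set of $n$-tuples of distinct points of $\bH$.
\end{prop}

\begin{proof}
Let $p_1,\dots,p_n\in\bH$ be distinct, and suppose that $p_1\in\pa\bH$. After a translation, $p_1=0$. Choose $r>0$ such that $|p_j|>r$ for $j\ge2$. For $z,z'$ near $p_1$ and $z_j$ near $p_j$, reflection positivity gives
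\[
|\hat S_n(z,z_2,\dots,z_n)-\hat S_n(z',z_2,\dots,z_n)|\le\|\hat\phi(z)-\hat\phi(z')\|_\theta\,\|\hat\phi(z_2)\cdots\hat\phi(z_n)\|_\theta .
\]
The second factor is bounded by \eqref{eq:thetabound}. The square of the first is an alternating sum of four values of \eqref{eq:Gtheta}, so it tends to zero as $z,z'\to p_1$.

We can therefore replace the points which approach the boundary, one at a time, by fixed points of $\HH$, with an arbitrarily small error. Since $S_n$ is continuous at distinct points of $\HH$, the Cauchy criterion is satisfied at $(p_1,\dots,p_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:boundary}, parts (1)--(3)]
The function $\cS_n$ is the restriction of $\hat S_n$ to the boundary. Each $\gamma\in\mathrm{PGL}_2(\RR)$ extends to an isometry of $\HH$, and $x(\gamma z)/x(z)\to|\gamma'(y)|$ as $z\to(0,y)$. This gives (1). Reflection positivity in $\{y=0\}$ passes to the limit. The cluster property and (3) follow from \eqref{eq:Ghat} and Proposition \ref{prop:ineq}.
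\end{proof}

\section{Non-triviality}\label{sec:nontrivial}

By Propositions \ref{prop:ineq} and \ref{prop:extension}, $\hat U_4$ is a continuous non-positive function of four distinct points of $\bH$. We must show that it has no zero with all four points on the boundary.

\subsection{Consequences of a zero}

Given distinct $p_1,\dots,p_4\in\bH$, define functions of $z\in\HH\setminus\{p_1,\dots,p_4\}$ by
\[
g_i(z)=x^\Delta\,\hat G(p_i,z),\qquad u_i(z)=x^\Delta\,\hat U_4(p_1,\dots,p_4)\big|_{p_i=z}.
\]
Thus $u_i$ is obtained by replacing the $i$-th point with $z$. The $g_i$ are smooth and positive, and the $u_i$ are continuous.

\begin{prop}\label{prop:zero}
Suppose that $|p_i|<r$ for $i=1,\dots,4$, and that $\hat U_4(p_1,\dots,p_4)=0$. Then on $\{|z|>r\}$, for all $i$ and $j$,
\begin{align}
g_iu_i&=g_ju_j,\label{eq:I}\\
g_iLu_i+u_iLg_i&=g_jLu_j+u_jLg_j,\label{eq:II}
\end{align}
the second identity in the sense of distributions.
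\end{prop}

\begin{proof}
By symmetry we may take $i=1$ and $j=2$. Let $\phi_1,\dots,\phi_4$ be independent copies of the field. Following \cite{EM}, make the orthogonal change of variables
\begin{align*}
\alpha_1&=\tfrac12(\phi_1+\phi_2+\phi_3+\phi_4),&\alpha_2&=\tfrac12(\phi_1+\phi_2-\phi_3-\phi_4),\\
\alpha_3&=\tfrac12(\phi_1-\phi_2+\phi_3-\phi_4),&\alpha_4&=\tfrac12(-\phi_1+\phi_2+\phi_3-\phi_4).
\end{align*}
Then
\[
\sum_k\phi_k^4=\frac14\sum_k\alpha_k^4+\frac32\sum_{k<l}\alpha_k^2\alpha_l^2-6\alpha_1\alpha_2\alpha_3\alpha_4 .
\]

\smallskip
\noindent\emph{Step 1: a positive functional.} On the lattice, the weight of the four copies is a positive function of the squares $\alpha_k(i)^2$, multiplied by
\[
\exp\Big(\sum_{k}\sum_{i\sim j}\alpha_k(i)\alpha_k(j)+\frac{3\lambda}2\sum_ia^2x_i^{-2}(\alpha_1\alpha_2\alpha_3\alpha_4)(i)\Big).
\]
Let $A=\prod_k\alpha_k(f_k)$ with $f_k\ge0$. Expanding the exponential shows that $\langle AF\rangle\ge0$ whenever $F$ is a non-negative polynomial in the squares. By Cauchy--Schwarz,
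\begin{equation}\label{eq:CS}
\langle AY\rangle^2\le\langle A\rangle\langle AY^2\rangle
\end{equation}
for every real polynomial $Y$ in the squares.

We use two such polynomials at each site. With $\mathbf V=\sum_kV(\phi_k)$, they are
\[
Y_0=\alpha_1^2-\alpha_2^2,\qquad Y_1=(\alpha_1\pa_{\alpha_1}-\alpha_2\pa_{\alpha_2})\mathbf V .
\]
Note that $Y_1$ is a polynomial in the squares, because $\alpha_1\pa_{\alpha_1}-\alpha_2\pa_{\alpha_2}$ annihilates $\alpha_1\alpha_2\alpha_3\alpha_4$. Set
\[
\phi_+=\phi_1+\phi_2,\quad \phi_-=\phi_3+\phi_4,\quad V'_+=V'(\phi_1)+V'(\phi_2),\quad V'_-=V'(\phi_3)+V'(\phi_4).
\]
Then
\begin{equation}\label{eq:Y}
Y_0=\phi_+\phi_-,\qquad Y_1=\tfrac12(V'_+\phi_-+V'_-\phi_+).
\end{equation}
These are sums of products of Wick powers of different copies. Hence \eqref{eq:CS} passes to $\mu_\Omega^{\otimes4}$, with $Y=\int\chi Y_l$ for $l=0,1$ and any real test function $\chi$.

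\smallskip
\noindent\emph{Step 2: removing the cutoffs.} Let $\chi$ be supported in $\{|z|>r\}$, and the $f_k$ in $\{|z|<r\}$. Let $\Omega$ be symmetric under the reflection $\theta$ in $\{|z|=r\}$. By reflection positivity and Lemma \ref{lem:local},
\[
\langle AY^2\rangle\le\|A\|_\theta\,\langle Y^4\rangle^{1/2}\le K_\chi\|A\|_\theta .
\]
Now let $\Omega$ increase to $\HH$, and then let the $f_k$ tend to point masses at distinct points $z_k\in\HH$. For $A=\prod_k\alpha_k(z_k)$ and the measure $\mu^{\otimes 4}$, we obtain
\begin{equation}\label{eq:key}
\Big(\int\chi(z)\langle AY_l(z)\rangle\,dz\Big)^2\le K_\chi\,\langle A\rangle\,\|A\|_\theta,\qquad l=0,1,
\end{equation}
with $K_\chi$ independent of the $z_k$.

\smallskip
\noindent\emph{Step 3: evaluation.} The two-point function of $\alpha_k$ and $\alpha_l$ is $\delta_{kl}G$. The joint cumulant of $\alpha_1,\dots,\alpha_4$ is $-\frac14U_4$. In particular
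\[
\langle A\rangle=-\tfrac14U_4(z_1,\dots,z_4).
\]
Consider
\[
T(z,w)=\alpha_1(z)\alpha_1(w)-\alpha_2(z)\alpha_2(w)=\tfrac12\big(\phi_+(z)\phi_-(w)+\phi_-(z)\phi_+(w)\big),
\]
and expand $\langle AT(z,w)\rangle$ in cumulants. Each of the two products contains the terms $-\frac1{16}U_6(z_1,\dots,z_4,z,w)$ and $G(z,w)\langle A\rangle$, and these cancel in the difference. There is no complete pairing, since $\alpha_3$ occurs only once.

What remains is
\begin{equation}\label{eq:T}
-4\langle AT(z,w)\rangle=\tilde g_1(z)\tilde u_1(w)+\tilde g_1(w)\tilde u_1(z)-\tilde g_2(z)\tilde u_2(w)-\tilde g_2(w)\tilde u_2(z),
\end{equation}
where $\tilde g_k=G(z_k,\cdot)$, and $\tilde u_k$ is $U_4(z_1,\dots,z_4)$ with $z_k$ replaced by the variable point. Setting $w=z$ gives
\begin{equation}\label{eq:Y0}
-2\langle AY_0\rangle=\tilde g_1\tilde u_1-\tilde g_2\tilde u_2 .
\end{equation}

In the second expression for $T$, the points $z$ and $w$ always belong to different copies. Thus $\langle AT(z,w)\rangle$ is a finite sum of products of a function of $z$ and a function of $w$, and \eqref{eq:SDgeneral} can be applied in $z$ without producing a term on the diagonal. By \eqref{eq:Y}, this gives $L_z\langle AT(z,w)\rangle|_{w=z}=-\langle AY_1(z)\rangle$. Therefore
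\begin{equation}\label{eq:Y1}
4\langle AY_1\rangle=\tilde g_1L\tilde u_1+\tilde u_1L\tilde g_1-\tilde g_2L\tilde u_2-\tilde u_2L\tilde g_2 .
\end{equation}

\smallskip
\noindent\emph{Step 4: the limit $z_k\to p_k$.} Multiply \eqref{eq:key} by $\prod_kx_k^{-2\Delta}$. The right-hand side tends to zero, by \eqref{eq:thetabound} and the hypothesis $\hat U_4(p_1,\dots,p_4)=0$.

On $\{|z|>r\}$, Proposition \ref{prop:extension} shows that $\prod_{l\ne k}x_l^{-\Delta}\,\tilde u_k\to u_k$ locally uniformly. Furthermore $x_k^{-\Delta}\tilde g_k\to g_k$ locally uniformly with all derivatives. Indeed, by \eqref{eq:spectral} every derivative of $e^{\Delta t}G(t)$ of positive order tends to zero as $t\to\infty$. Thus \eqref{eq:Y0} gives \eqref{eq:I}, and \eqref{eq:Y1} gives \eqref{eq:II}.
\end{proof}

\subsection{Propagation into the bulk}

\begin{lemm}\label{lem:propagation}
If $\hat U_4$ vanishes at some quadruple of distinct boundary points, then the function $R$ in \eqref{eq:SDinf} vanishes identically.
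\end{lemm}

\begin{proof}
By symmetry and conformal covariance, we may assume that the four points are $y_1=1$, $y_2=-1$, and $y_3,y_4\in(-1,1)$. Proposition \ref{prop:zero} then applies for every $r>1$. Hence \eqref{eq:I} and \eqref{eq:II} hold on
\[
\mathcal Q=\{z\in\HH:|z|>1\}.
\]
By \eqref{eq:I}, we can write $u_1=\psi g_2$ and $u_2=\psi g_1$ with $\psi$ continuous on $\mathcal Q$. When this is substituted into \eqref{eq:II}, all terms containing $L$ cancel. What is left is the transport equation
\[
\nabla\psi\cdot\nabla(g_2/g_1)=0 .
\]
By \eqref{eq:Ghat}, $g_2/g_1=(|z-1|/|z+1|)^{2\Delta}$. Its gradient lines are the circular arcs joining $-1$ to $1$. Such arcs foliate $\mathcal Q$, and $\psi$ is constant along each of them. On the other hand, as $z\to y_2$,
\[
\psi(z)=\frac{\hat U_4(y_1,z,y_3,y_4)}{\hat G(y_1,z)}\longrightarrow\frac{\hat U_4(y_1,y_2,y_3,y_4)}{\hat G(y_1,y_2)}=0 .
\]
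Therefore $\psi=0$ on $\mathcal Q$, and so $u_1=0$ on $\mathcal Q$.

This is the case $k=1$ of the following claim: for $1\le k\le4$ and points $z_i\in\HH$,
\begin{equation}\label{eq:induction}
\hat U_4(z_1,\dots,z_k,y_{k+1},\dots,y_4)=0\quad\text{if }1<|z_1|<\dots<|z_k| .
\end{equation}
Suppose that \eqref{eq:induction} holds for some $k\le3$. Apply Proposition \ref{prop:zero} to the quadruple in \eqref{eq:induction}, with any $r>|z_k|$. On $\{|z|>|z_k|\}$ we obtain $g_ku_k=g_{k+1}u_{k+1}$. Here $u_k=0$ by the induction hypothesis. Hence $u_{k+1}=0$, which is \eqref{eq:induction} for $k+1$.

Recall that $U_4$ is continuous on all of $\HH^4$. The case $k=4$ therefore gives $U_4(z,z,z,w)=0$ whenever $1<|z|<|w|$. Such pairs realize every positive distance, and $R$ is a continuous function of the distance, so $R=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:boundary}, part (4)]
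Suppose that the strict inequality fails somewhere. Since $\hat U_4\le0$, Lemma \ref{lem:propagation} shows that $R=0$. Set
\[
J=V'-M\phi=\lambda\big(\wick{\phi^3}-3\tau\phi\big).
\]
For $z\ne w$ we have $\langle J(z)\phi(w)\rangle=-R(z,w)=0$. Applying $L_w+M$ and using \eqref{eq:SDgeneral}, we find that $\langle J(z)J(w)\rangle=0$ for $z\ne w$.

On the other hand, the moment--cumulant formula gives
\[
\lambda^{-2}\langle J(z)J(w)\rangle=6G(z,w)^3+9G(z,w)\,U_4(z,z,w,w)+U_6(z,z,z,w,w,w).
\]
The cumulants $U_4$ and $U_6$ are locally bounded, while $G(z,w)\to\infty$ as $w\to z$. The right-hand side therefore tends to $+\infty$, which is a contradiction.
\end{proof}

\appendix

\section{Auxiliary estimates}\label{app}

\subsection{Convolution on the hyperbolic plane}

\begin{lemm}\label{lem:conv}
If $s>s'>1/2$ and $p\ge0$, then $(e^{-sd}\ell^p)*(e^{-s'd}\ell^p)\le Ke^{-s'd}$.
\end{lemm}

\begin{proof}
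Let $t=d(z,w)$, and let $v$ be the variable of integration. The unit balls about $z$ and $w$ contribute $O(e^{-s't})$, since $\ell$ belongs locally to every $L^q$ with $q<\infty$. Elsewhere $\ell=1$. If $t\le1$, the remaining integral is bounded because $s+s'>1$.

If $t\ge1$, use polar coordinates $(r,\vartheta)$ about $z$, with $r\ge1$ and $|\vartheta|\le\pi$. Then
\[
\cosh d(v,w)=\cosh(t-r)+\sinh t\,\sinh r\,(1-\cos\vartheta)\ge c\,e^{t-r}(1+e^{2r}\vartheta^2).
\]
The remaining integral is therefore at most
\[
Ke^{-s't}\int_1^\infty e^{(s'-s)r}\int_\RR(1+e^{2r}\vartheta^2)^{-s'}e^r\,d\vartheta\,dr\le Ke^{-s't}.\qedhere
\]
\end{proof}

\subsection{Nelson's estimate with a background field}

\begin{lemm}\label{lem:nelson}
Let $D$ be a disc. There is $K$ such that for every real $k\in L^6(D)$,
\[
\Big|\int V_D(\xi+k)\,d\mu^0_D(\xi)\Big|+\log\int e^{-4V_D(\xi+k)}\,d\mu^0_D(\xi)\le K(1+\|k\|_{L^6})^4 .
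\]
\end{lemm}

\begin{proof}
Set $N=1+\|k\|_{L^6}$. By the addition formula for Hermite polynomials,
\[
V_D(\xi+k)=\sum_{j=0}^4\int_D a_j\,\wick{\xi^j}_D,
\]
where the Wick powers on the right refer to $C_D$, and the $a_j$ are polynomials in $k$ and $b_D$. We have $\|a_0\|_{L^1}\le KN^4$, which bounds the mean. For $j\ge1$ we have $\|a_j\|_{L^2}\le KN^3$.

Let $V_{D,\eps}$ be obtained by mollifying $\xi$ at scale $\eps\le1/2$. There is $\vartheta>0$ such that
\[
\|V_D-V_{D,\eps}\|_{L^2(\mu^0_D)}\le K\eps^\vartheta N^3 .
\]
Moreover $V_{D,\eps}\ge-K|\log\eps|^2$, uniformly in $k$. Indeed, its integrand is a combination of $H_4$ and $H_2$, of variance at most $K|\log\eps|+b_D$, evaluated at $\xi_\eps+k$.

By hypercontractivity, there is $c>0$ such that
\[
\mu^0_D\big(V_D\le-K|\log\eps|^2-1\big)\le\exp\big(-c(\eps^\vartheta N^3)^{-1/2}\big)\quad\text{if }\eps^\vartheta N^3\le c .
\]
Integrating this tail bound gives $\log\int e^{-4V_D}d\mu_D^0\le K(1+\log N)^2$.
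\end{proof}

\end{document}
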